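# The Cauchy problem for the semiclassical Einstein equation without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the four-dimensional semiclassical Einstein–Klein–Gordon equation is locally well posed for smooth metrics and Hadamard states. No symmetry, analyticity or smallness is assumed. The mass, curvature coupling and renormalization constants are arbitrary, except for one degenerate choice at conformal coupling. For non-conformal coupling we also solve the infinite tower of initial constraints with positive states. In particular, every Taylor series of a Lorentzian metric occurs in some solution.

## 1. Introduction

### 1.1 The equation

We use signature $(-+++)$ and write $P=-\Box+q$ with $q=m^2+\xi R$. Let $\sigma$ be Synge's function. Indices on $\sigma$ denote covariant derivatives, primed at the second point, and $[\cdot]$ denotes restriction to the diagonal. With $\sigma_+=\sigma+i0(t-t')$, the Hadamard parametrix is
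$$H_J=\frac1{8\pi^2}\Big(\frac U{\sigma_+}+\sum_{j=0}^Jv_j\sigma^j\log\sigma_+\Big).$$
Its coefficients are symmetric [Mo1].

A state with two-point function $\omega$ is *Hadamard* if $W=\omega-H_J$ is $C^J$ near the diagonal for every $J$. This is equivalent to the microlocal spectrum condition [Ra]. On globally hyperbolic spacetimes such states exist [FNW], and the property propagates from a neighbourhood of any Cauchy surface [FSW].

Put $\Phi=[W]$, $\Psi_{ab}=[\nabla_{(a}\nabla_{b')}W]$ and $\bar h=h-\frac12g\operatorname{tr}h$. The renormalized stress tensor is
$$\langle T\rangle=\bar\Psi-\tfrac12m^2g\Phi+\xi(\mathrm{Ein}+g\Box-\nabla\nabla)\Phi+\frac{[v_1]}{4\pi^2}g+c_1m^4g+c_2m^2\mathrm{Ein}+c_3I_1+c_4I_2,\tag{1}$$
where $I_1,I_2$ are the variations of $\int R^2$ and $\int R_{ab}R^{ab}$. It is divergence free [Mo2]. The semiclassical Einstein equation is
$$\mathcal E:=\langle T\rangle-\kappa^{-1}(\mathrm{Ein}+\Lambda g)=0 .$$

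For $\xi=\frac16$ the trace anomaly gives
$$\operatorname{tr}\mathcal E=b\,\Box R-m^2\Phi+(\text{a polynomial in the undifferentiated curvature}),\tag{2}$$
where $b$ is a nonconstant affine function of $c_3,c_4$. **We assume throughout that $\xi\neq\frac16$ or $b\neq0$.**

### 1.2 Previous results

For flat cosmological metrics, existence was proved by Pinamonti [Pi] and Pinamonti–Siemssen [PS] at conformal coupling. General coupling was treated by Gottschalk–Siemssen [GS] and Meda–Pinamonti–Siemssen [MPS]. The passage to non-cosmological spacetimes is posed as a problem in [GS].

Static and conformally static cases are treated in [Sa, JA1, JM]. The linearization at the Minkowski vacuum is solved in [GMMPS], following [Ho, FW].

Without symmetry, the best result I know is that of Juárez-Aubry [JA2]. It concerns $\xi=\frac12$, analytic data, and special two-point functions for which the equation becomes local. Their positivity is left open.

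Juárez-Aubry, Kay, Miramontes and Sudarsky [JKMS] conjectured that a metric, its first three time derivatives and a "surface Hadamard" state have a unique development. They also asked for which metric data such states exist.

### 1.3 New results

An *initial datum* on a 3-manifold $\Sigma$ consists of a Riemannian metric $\gamma_0$, symmetric tensors $\gamma_1,\gamma_2,\gamma_3$, and a state $\varpi$ on the CCR algebra of Cauchy data. A *development* is a smooth globally hyperbolic spacetime with Cauchy surface $\Sigma$ such that:

- in Gaussian coordinates, $g=-dt^2+\gamma(t)$ with $\partial_t^j\gamma(0)=\gamma_j$ for $j\le3$;
- the state with Cauchy data $\varpi$ is Hadamard;
- $\mathcal E=0$.

The datum is *admissible* if some metric $g_0$ has the first two properties and $\mathcal E$ vanishes to infinite order on $\Sigma$. This condition is necessary for a development to exist, and it involves only $\varpi$ and a formal power series in $t$ (see §2). It is our precise reading of the surface Hadamard condition of [JKMS].

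**Theorem A.**

(a) *Every admissible datum has a development.*

(b) *Any two developments of a datum coincide near $\Sigma$ in Gaussian coordinates.*

(c) *Suppose a sequence of admissible data converges near $p\in\Sigma$, in the sense that $g_0$ converges in $C^\infty$ and $W$ converges in each $C^k$ (for large $J$). Then the solutions exist on a common neighbourhood of $p$ and converge there in $C^\infty$.*

**Theorem B.** *Let $\xi\ne\frac16$, and let $g_0=-dt^2+\gamma(t)$ be any smooth metric near $\Sigma$.*

(a) *Every $p\in\Sigma$ has a neighbourhood $\Sigma'\subset\Sigma$ along which $g_0$ agrees to infinite order with the metric of a solution with a Hadamard state.*

(b) *There is an open convex cone $\mathcal C_\xi$ of symmetric tensors, containing $dt^2+\frac13\gamma$, with the following property. If $\Sigma$ is closed and $\mathrm{Ein}(g_0)+\Lambda g_0\in\mathcal C_\xi$ along $\Sigma$, then one can take $\Sigma'=\Sigma$ for all small $\kappa>0$. In particular, every closed Riemannian 3-manifold is a Cauchy surface of a solution for small $\kappa$.*

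These results are local in time. We do not address the further conjectures of [JKMS] on the limit $\hbar\to0$.

**The difficulty.** The linearized operator is nonlocal and loses four derivatives along the light cone. Its model $\Box^2\log(-\Box)$ has an inverse that gains only two. We show that the excess lies entirely in a symmetrized gradient and in the variation of $R$. The first is removed using conservation. The second becomes an independent unknown, as in Noakes' treatment of quadratic gravity [No]. We then invert the logarithm, as [MPS] did in one variable, and run a Newton iteration with smoothing [Na].

## 2. Dependence of the state on the metric

Suppose two metrics agree to infinite order on $\Sigma$. Then Cauchy data that are Hadamard for one are Hadamard for the other, and $\mathcal E$ has the same Taylor series on $\Sigma$. To see this, replace first the future half of the metric and then the past half. Each step leaves the metric and the state unchanged on one side of $\Sigma$.

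**Localization.** Fix $p\in\Sigma$ and coordinates centred at $p$ with $g_0(p)=\eta$. Changing $g_0$ away from $p$, we may take it to be a metric on $[-1,1]\times\mathbb T^3$, uniformly close to $\eta$ and flat near $t=-1$. Fix a Hadamard state in the flat region. Adding a smooth bisolution with cut-off Cauchy data, we make its two-point function agree with the given one near $(p,p)$. Positivity is not needed in §§2–5.

We work on domains $\Omega=\{t\le\varphi(\vec x)\}\subset\mathbb R^4$, where $\varphi$ is $\frac12$-Lipschitz and $\Omega\cap\{t\ge0\}$ lies in a fixed small convex neighbourhood $O$ of $p$. The main example is $\Omega_T=\{t\le T-|\vec x|/2\}$. **All constants are independent of $\Omega$.** Let $\mathcal D$ denote the smooth tensors on $\Omega$ that vanish for $t\le0$.

For small $g-g_0\in\mathcal D$, extend $g-g_0$ by Stein's operator [St, Ch. VI] and a cutoff. This operator is bounded on every $C^k$ and uses only values at earlier times. Propagate $\omega$ from $t<0$. The result is Hadamard, and by causality $\mathcal E(g)|_\Omega$ does not depend on the extension. Let $L=D\mathcal E(g)$.

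**Smoothing.** Let $\Pi_\theta$ be convolution with $\theta^4\rho(\theta\,\cdot)$, where $\rho$ is a Schwartz function supported in $\{t\ge|\vec x|\}$, with integral one and vanishing higher moments. It acts on $\mathcal D$. In both scales $C^k(\Omega)$ and $H^k(\Omega)$ it satisfies
$$\|\Pi_\theta u\|_{(j+k)}\le C\theta^k\|u\|_{(j)},\qquad\|u-\Pi_\theta u\|_{(j)}\le C\theta^{-k}\|u\|_{(j+k)}.$$
The usual interpolation inequalities follow. Taking $K$ large gives, in either scale:

**(I)** If $\|u\|_{(j)}\le CN^{-M}$ and $\|u\|_{(K)}\le C_KN^{K+d}$ for all $K$, then $\|u\|_{(k)}\le C_kN^{k-j-M+1/2}$ for $k\ge j$.

Write $u=\mathcal O_N(A)$ if $\|u\|_{C^k}\le C_kAN^k$ for all $k$. Fix $k_0$ large and $\delta$ small. Call $g$ *$N$-regular* if
$$\|g-g_0\|_{C^{k_0}}\le\delta,\qquad\partial^{k_0}g=\mathcal O_N(1).$$
Constants below may depend on the constants in this definition, but not on $N$. Increasing $N$ preserves $N$-regularity.

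In the next two lemmas $q$ is independent of $g$. A dot denotes the derivative along $(g+sh,q+s\dot q)$, with $h,\dot q\in\mathcal D$.

**Lemma 1.** *Given $n$, the following holds for $J$ and $k_0$ large. Let $(g_s,q_s)$ be a smooth finite-parameter family, independent of $s$ for $t\le0$, with $\|g_s-g_0\|_{C^{k_0}}\le\delta$. Then $W_s$ is $C^n$ in $(s,x,x')$ for $x,x'\in O$, with bounds depending only on the $C^{k_0}\times C^{k_0-2}$ norm of the family.*

**Lemma 2.** *There is an absolute constant $d$ such that, if $g$ is $N$-regular and $q,h,\dot q=\mathcal O_N(1)$, then $\Phi,\Psi,\dot\Phi,\dot\Psi=\mathcal O_N(N^d)$.*

*Proof of both lemmas.* As in [GS], we evolve regularized equal-time data. Put
$$w=\omega-\chi(\nu(\vec x-\vec x'))H_J,$$
where $\chi=1$ near $0$ and has small support. On a strip $|t-t'|\le c/\nu$, the derivatives of the cutoff are supported at spacelike separation. By the transport equations, $PH_J$ is a smooth function plus a smooth multiple of $\sigma^J\log\sigma_+$. Hence $P_xw$ and $P_{x'}w$ are $C^{J-1}$ and are determined by the local geometry.

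Let $\mathcal U$ be the evolution of Cauchy data for $P$. The data $\mathbf w(t)=(w,\partial_tw,\partial_{t'}w,\partial_t\partial_{t'}w)|_{t'=t}$ satisfy
$$\mathbf w(t)=\mathcal U(t,-1)^{\otimes2}\mathbf w(-1)+\int_{-1}^t\mathcal U(t,t_1)^{\otimes2}\mathbf f(t_1)\,dt_1,\tag{3}$$
where $\mathbf f$ is formed from $P_xw$, $P_{x'}w$ and their first time derivatives.

For Lemma 1, fix $\nu$ and apply energy estimates to (3) and its $s$-derivatives. Then evolve in $t$ alone across the strip, and use Sobolev embedding. Only finitely many derivatives of the family enter.

For Lemma 2, fix $k$, take $\nu=N$, and take $J$ large depending on $k$. After dilation by $N$ about any point, the metrics, potentials and variations form bounded sets in $C^\infty$. So the derivatives of $\mathbf f$ and $\mathbf w(-1)$ of order $i\le k$ are $O(N^{i+d_0})$, with $d_0$ independent of $k$ and $J$.

Since $\partial g=\mathcal O_N(1)$, the energy estimate bounds $\mathcal U$ uniformly in the norm $\sum_{|\beta|\le k}N^{-|\beta|}\|\partial^\beta\cdot\|_{H^1\oplus L^2}$. Thus (3) propagates these bounds. Time derivatives are recovered from the equation. Sobolev embedding and one $s$-derivative cost a fixed power of $N$. Finally, $\Phi$ and $\Psi$ do not depend on $J\ge2$. ∎

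Fix $n=200$ and the corresponding $H=H_J$. Lemma 1 gives
$$\|Lh\|_{C^0}\le C\|h\|_{C^{k_0}},\qquad\|\mathcal E(g+h)-\mathcal E(g)-Lh\|_{C^0}\le C\|h\|^2_{C^{k_0}}.\tag{4}$$
By both lemmas and (I), $\Phi$, $\Psi$ and their first two derivatives are $\mathcal O_N(1)$.

## 3. Operators supported in the light cone

In §§3–5, $g$ is $N$-regular. A coefficient $a(x,y)$ is *regular* if its derivatives up to a fixed large order are $\mathcal O_N(1)$. The bitensors $\sigma,U,v_j$ and the parallel transport $g_a{}^{c'}$ come from ordinary differential equations along geodesics. Their $C^k$ norms are therefore at most $C_k(1+\|g\|_{C^{k+r}})$ with $r$ fixed. Only finitely many such objects occur, so all are regular when $k_0$ is large.

Put
$$\|u\|_k=\sum_{|\beta|\le k}N^{-|\beta|}\|e^{-\mu t}\partial^\beta u\|_{L^2(\Omega)}.$$
A retarded operator on $\mathcal D$ is *bounded* if, for each $k$, its norm for $\|\cdot\|_k$ is at most $C_k$ whenever $\mu\ge\mu_k$ and $N\ge e^{2\mu}$. It is *small* if the norm is at most $C_k/\mu$. The letter $S$ denotes any small operator.

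Let $G$ be the retarded inverse of the scalar $\Box$, acting on components, and let $G_P$ be that of $P$. The weighted energy estimate and its dual show that
$$G,\quad\partial G,\quad G\partial,\quad\partial^2G^2\quad\text{are small.}\tag{5}$$
For the last one, use $\Box\partial G^2=\partial G+[\Box,\partial]G^2$ and absorb the commutator. The same bounds hold when lower-order terms are added to $\Box$.

The Riesz kernels [BGP, Ch. 1] are
$$\mathcal R^\alpha(x,y)=\frac{2^{1-2\alpha}(-2\sigma)^{\alpha-2}}{\pi\,\Gamma(\alpha)\Gamma(\alpha-1)}\,1_{y\in J^-(x)},$$
continued to entire functions of $\alpha$. One has $\mathcal R^0=\delta$. Put $Y_a=\nabla_a+g_a{}^{c'}\nabla_{c'}$. Then
$$2\alpha\nabla\mathcal R^{\alpha+1}=-\mathcal R^\alpha\nabla\sigma,\qquad(\Box+2\nabla\log U\cdot\nabla)\mathcal R^{\alpha+1}=-\mathcal R^\alpha,\qquad Y_a\mathcal R^\alpha=0.\tag{6}$$
The first two identities hold in either variable. All three follow by direct computation for large $\alpha$, and then by continuation.

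Write $\mathcal R_j^{(l)}=\partial_\alpha^l\mathcal R^\alpha|_{\alpha=j}$ and
$$\ell=-\mathcal R_0^{(1)}.$$
In Minkowski space, $\ell=\log(-\Box)$.

A *cone operator* has as kernel a finite sum of terms $a\mathcal R_j^{(l)}$, with $a$ regular and $j\in\mathbb Z$. By (6), cone operators are closed under differentiation in either variable. For $r\ge0$, let $\mathcal K^r$ consist of those in which every term has either $j>-r$, or $j=-r$ and $l\le1$.

**Lemma 3.**

(a) *The kernel $a\mathcal R_j^{(l)}$ is small if $j\ge1$. The kernel $a\ell$ is small if $[a]=0$.*

(b) *For each real $c$, the operator $\ell+c$ is a bijection of $\mathcal D$ with bounded retarded inverse.*

(c) *If $K\in\mathcal K^r$ and $r\le2$, then*
$$KG^r=\ell a_1+a_0+\ell S+S,$$
*where $a_0,a_1$ are, up to sign, the diagonal values of the coefficients with $j=-r$. For $r=1$, one may replace $\ell S$ by $S\ell$. For $r\le1$, $KG^{r+1}$ is small.*

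*Proof.* (a) Regard a kernel at fixed times $t>t'$ as an operator on $L^2(\mathbb R^3)$, and put $\tau=t-t'$. A uniformly bounded fixed-time norm gives smallness for $k=0$.

Multiplying a kernel by a regular $a$ multiplies its fixed-time norm by at most $C$, by Fourier expansion of $a$. If $[a]=0$, the factor is $C\tau$. Indeed the kernel is supported in $|\vec x-\vec y|\le2\tau$, so one can localize to cubes of side $\tau$ and rescale.

The matrix $\partial_{\vec x}\partial_{\vec y}\sigma$ is close to $-I$. By Hörmander's $TT^*$ estimate [Hö], the kernel $ae^{i\lambda\sigma}$ has fixed-time norm $O(\langle\lambda\rangle^{-3/2})$. As a function of $\sigma$, cut off to a compact set, $\mathcal R^\alpha$ has Fourier transform $O(\langle\lambda\rangle^{1-\operatorname{Re}\alpha})$. So the fixed-time operators $a\mathcal R^\alpha$ are holomorphic and uniformly bounded on compact subsets of $\operatorname{Re}\alpha>\frac12$. Cauchy's formula handles $j\ge1$.

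For $t>t'$ we have
$$G_P=-2\operatorname{Im}\omega=U\mathcal R^1+\sum_{j\ge2}a_j\mathcal R^j-2\operatorname{Im}W.$$
By the energy estimate, $G_P$ and $\nabla_{c'}G_P$ are bounded at fixed times. Using $[U]=1$, $[\nabla U]=0$ and (6), we obtain
$$\sigma_{c'}\ell=2\nabla_{c'}\mathcal R^1=2\nabla_{c'}G_P+O(\tau)\tag{7}$$
in fixed-time norm. If $[a]=0$, then $a=a^{c'}\sigma_{c'}$. This proves (a) for $k=0$.

For any of our kernels $\mathcal R$, the last identity in (6) gives
$$\partial_b\circ(a\mathcal R)=(a\,g_b{}^{c'}\mathcal R)\circ\partial_{c}+(Y_ba+a\nabla_{c'}g_b{}^{c'})\mathcal R.\tag{8}$$
The field $Y_b$ is tangent to the diagonal, and $[\nabla_{c'}g_b{}^{c'}]=0$. Iterating (8) proves (a) for all $k$.

(b) Since $\tau=-\sigma^{c'}\nabla_{c'}t+O(|x-y|^2)$, equation (7) gives
$$\tau\ell=-2\,\mathrm{Cos}(t,t')+O(\tau).$$
Here $\mathrm{Cos}(t,t')f$ is the value at time $t$ of the solution of $Pu=0$ with data $(f,0)$ at time $t'$.

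The transpose of this operator acts on solutions vanishing at time $t$. It sends their momentum density at $t$ to their momentum density at $t'$. Weight the energy density so that its kinetic part is the square of the momentum density. The energy estimate then gives $\|\mathrm{Cos}(t,t')\|\le1+C\tau$. Hence
$$\|\ell(t,t')\|_{L^2\to L^2}\le2/\tau+C.\tag{9}$$

Next we identify the contribution of $\tau=0$. The substitution $y=x-\tau(1,\vec\zeta)$ gives
$$\mathcal R^\alpha u(x)=\frac1{\Gamma(\alpha)}\int_0^\infty\tau^{2\alpha-1}M_\alpha(x,\tau)\,d\tau .$$
Here $M_\alpha$ is smooth for $\tau\ge0$ and entire in $\alpha$, and $M_\alpha(x,0)$ is a multiple of $u(x)$. Since $\mathcal R^0=\delta$, we have $M_0(x,0)=2u(x)$.

Take a smooth $\chi$ with $0\le\chi\le1$, zero on $[0,1]$ and one on $[2,\infty)$. Let $K_\epsilon$ have kernel $\chi(\tau/\epsilon)\ell$. Differentiating at $\alpha=0$ shows that $\ell$ is the limit of
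$$\ell_\epsilon=2\log(1/\epsilon)+c_*(x)+K_\epsilon$$
for a regular function $c_*$. The error is $O(\epsilon)$ in each $C^k$, uniformly for $u$ bounded in a higher norm.

By (9), for $\epsilon\le1/\mu$,
$$\|K_\epsilon u\|_k\le\big(2\log(1/\epsilon)-2\log\mu+C_k\big)\|u\|_k.\tag{10}$$
For $k=0$ this is Young's inequality. For $k>0$, commute derivatives using (8). Each commutator coefficient is either $\chi(\tau/\epsilon)$ times a factor vanishing on the diagonal, or $\epsilon^{-i}\chi^{(i)}(\tau/\epsilon)$ times $i\ge1$ such factors. The corresponding fixed-time norms have $\tau$-integrals bounded independently of $\epsilon$, so they contribute only to $C_k$.

For large $\mu$, (10) and a Neumann series invert $\ell_\epsilon+c$, with inverse of norm at most one. Letting $\epsilon\to0$ gives $\|u\|_k\le\|(\ell+c)u\|_k$. Given $f\in\mathcal D$, the functions $(\ell_\epsilon+c)^{-1}f$ are eventually bounded in every $H^k$. A subsequence converges to a smooth solution of $(\ell+c)u=f$. Retardation passes to the limit.

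(c) The second identity in (6) and integration by parts give
$$a\mathcal R^\alpha=-(a\mathcal R^{\alpha+1})\circ\Box+(a'\mathcal R^{\alpha+1})\circ\partial+a''\mathcal R^{\alpha+1}.$$
Apply this $r$ or $r+1$ times, and use (a) and (5). This proves the first and last assertions.

For $r=1$ it remains to commute $\ell$ with regular functions, with $G$ and with $\partial G$. By (a), (8) and (6),
$$[a,\ell]=S,\qquad[\partial,\ell]=S\partial+S,\qquad[\Box,\ell]\in S\partial+\mathcal K^0 .$$
The last formula uses $[\nabla U]=0$. Thus $[\ell,G]=G[\Box,\ell]G$ and $[\ell,\partial G]=[\ell,\partial]G+\partial G[\Box,\ell]G$ are small. ∎

## 4. The structure of the linearized equation

### 4.1 Contact terms

Call a rule assigning an operator to $(g,q)$ *natural of weight $d$* if it has the following three properties.

- It is local, and covariant under isometries preserving time orientation.
- It is $C^5$ in the parameters of smooth families near $(\eta,0)$.
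- It scales like $d$ derivatives, up to a polynomial in the logarithm of the scale.

Here $q$ and the curvature have weight 2. Cone operators whose coefficients are homogeneous covariant expressions in $\sigma,U,v_j,g_a{}^{c'},q$ and the curvature are natural. "Natural cone operator" will mean one of these. The next lemma is the scaling argument of Hollands and Wald [HW].

**Lemma 4.** *A natural operator of weight $d\le4$ supported on the diagonal is a differential operator whose coefficients are covariant polynomials in $q$, the curvature and their derivatives. It is its covariantized Minkowski value plus an operator of order at most $d-2$.*

*Proof.* In normal coordinates at a point, write the operator as $\sum e_\beta(g,q)\partial^\beta$. Put $g^\epsilon(z)=g(\epsilon z)$ and $q^\epsilon(z)=\epsilon^2q(\epsilon z)$.

The function $e_\beta(g^\epsilon,q^\epsilon)$ is $C^5$ at $\epsilon=0$. It is also $\epsilon^{d-|\beta|}$ times a polynomial in $\log\epsilon$. That polynomial must be constant, and zero if $|\beta|>d$. So $e_\beta(g,q)$ is a Taylor coefficient in $\epsilon$.

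Expand $(g^\epsilon,q^\epsilon)$ to order four in $\epsilon$. Treat the resulting coefficients, and the factor $\epsilon^5$ of the remainder, as independent parameters. The chain rule shows that $e_\beta$ is a universal polynomial of weight $d-|\beta|$ in the Taylor coefficients of $(g,q)$. In normal coordinates there is none of weight one. ∎

### 4.2 The response of the state

**Lemma 5.** *One has $\dot\Phi=\dot\Phi^\natural+\dot\Phi^{\rm r}$ and $\dot\Psi=\dot\Psi^\natural+\dot\Psi^{\rm r}$, where $\dot\Phi^\natural,\dot\Psi^\natural$ are natural cone operators in $(h,\dot q)$. If $\mathsf r$ is any of $\dot\Phi^{\rm r},\Box\dot\Phi^{\rm r},\dot\Psi^{\rm r}$, then*
$$\|e^{-\mu t}\partial^{\le j}\mathsf r(h,\dot q)\|_{L^2}\le C\big(\|e^{-\mu t}\partial^{\le j+1}h\|_{L^2}+\|e^{-\mu t}\partial^{\le j}\dot q\|_{L^2}\big),\quad j\le2,\tag{11}$$
*and $\mathsf r(G^2\,\cdot,G\,\cdot)$ is small.*

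*Proof.* On solutions of $Pf=0$, the variation $\dot P$ equals the symmetric operator
$$Qf=\nabla_c(\bar h^{cd}\nabla_df)+(\dot q+\tfrac12q\operatorname{tr}h)f .$$
Hence $\dot\omega=-(G_PQ\otimes1+1\otimes G_PQ)\omega$. Let $\mathcal V(f_1,f_2)=\int f_1Qf_2$, written with one derivative on each factor, and let $\omega_x=\omega(x,\cdot)$.

Suppose the variation is supported away from $J^+(x)\cup J^+(x')$. On its support, $G_P(x,\cdot)=i(\omega_x-\bar\omega_x)$. The mixed terms cancel, leaving
$$\dot\omega(x,x')=2\operatorname{Im}\mathcal V(\omega_x,\omega_{x'}).$$
By the microlocal spectrum condition we may differentiate and set $x'=x$ in this product. Substituting $\omega=H+W$ gives three terms:
$$2\operatorname{Im}\mathcal V(H_x,H_{x'}),\qquad-(G_PQ\otimes1+1\otimes G_PQ)\operatorname{Re}W,\qquad2\mathcal V(\operatorname{Im}W_x,\operatorname{Re}H_{x'})+(x\leftrightarrow x').\tag{12}$$

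For arbitrary variations, define $\dot\Phi^{\rm r},\dot\Psi^{\rm r}$ as the coincidence limits of the last two terms, with the third integrated over the past of $x$ only. The function $\operatorname{Im}W$ is $C^{200}$ and vanishes at spacelike separation. Its derivatives of order $i$ are therefore $O(|\sigma|^{(200-i)/2})$, and the third term gives retarded $C^{10}$ kernels.

Off the diagonal, the first term gives sums of kernels $a\operatorname{Im}(\sigma_+^j\log^l\sigma_+)$ supported in the past cone. They extend to natural cone operators, because $\operatorname{Im}(\sigma+i0)^s=\sin(\pi s)\max(-\sigma,0)^s$.

Subtract these operators and $\dot\Phi^{\rm r},\dot\Psi^{\rm r}$ from $\dot\Phi,\dot\Psi$. What remains is supported on the diagonal. It is independent of the state, since changing $\omega$ by a smooth bisolution changes $\dot\omega$ and the second term of (12) by the same amount. It is therefore local and covariant.

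Its dependence on parameters follows from Lemma 1, using a flat past with a fixed state. Under constant rescalings, $H$ is homogeneous up to a logarithmic multiple of $\sum v_j\sigma^j$. So the remainder is natural, and Lemma 4 lets us include it in $\dot\Phi^\natural,\dot\Psi^\natural$.

For (11), cut off $\operatorname{Re}W$ and expand it in a Fourier series $\sum f_i\otimes f_i'$. The second term of (12) then gives absolutely convergent sums of $f_i'\,G_PQf_i$ and $\nabla f_i'\,\nabla G_PQf_i$. Since $Qf_i$ contains one derivative of $h$ and none of $\dot q$, energy estimates prove (11). The $C^{10}$ kernels satisfy it trivially.

For higher derivatives, write $u=(h,\dot q)$ and $|u|_j=\|h\|_{H^{j+1}}+\|\dot q\|_{H^j}$. Suppose that $\nu\ge N$ and $|u|_j\le C_jA\nu^{j-1}$ for all $j\ge1$. Then $\|\mathsf ru\|_{H^1}\le CA$ by (11). Also $\mathsf ru=\mathcal O_\nu(A\nu^{d'})$ with $d'$ fixed, by Lemma 2 and because cone operators lose a fixed number of derivatives. By (I),
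$$\|\mathsf ru\|_{H^k}\le C_kA\nu^{k-1/2}\qquad(k\ge1).$$

Apply this to $\Pi_Nu$, with $\nu=N$ and $A=|u|_1$. Apply it also to $(\Pi_{2\nu}-\Pi_\nu)u$, with $\nu=2^iN$ and $A=\nu^{-k}|u|_{k+1}$. Summing gives
$$\|\mathsf ru\|_{H^k}\le C_kN^{-1/2}\big(N^k|u|_1+|u|_{k+1}\big).$$
Since $N^{-1/2}e^\mu\le1$, this and (11) give $\|\mathsf ru\|_k\le C_k(\|\partial^{\le2}h\|_k+\|\partial^{\le1}\dot q\|_k)$. Now use (5). ∎

### 4.3 Removing the excess derivatives

From now on $\dot q=\xi R'h$, where
$$R'h=\operatorname{div}\operatorname{div}h-\Box\operatorname{tr}h-\mathrm{Ric}\cdot h .$$
For a covector $X$, put $\mathsf DX=\nabla_{(a}X_{b)}-\frac12g\operatorname{div}X$.

We need one flat computation. For a unit spatial covector $\zeta$, consider the massless wave $\cos(t+\vartheta)e^{i\zeta\cdot\vec x}$. The stress tensors of its real and imaginary parts add up to
$$\tfrac12(dt^2+\zeta^2)+\cos(2t+2\vartheta)\,\Theta(\zeta),\qquad\Theta(\zeta)_{ik}=\tfrac12\big(\zeta_i\zeta_k+(4\xi-1)\delta_{ik}\big).\tag{13}$$
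Thus $\Theta(\zeta)$ is, up to a nonzero factor, the matrix element of $T$ between the vacuum and a pair of particles, in the rest frame of the pair. Its trace is $6\xi-1$.

**Proposition 6.** *There are linear operators $\mathcal A,\mathcal B,X$ on $\mathcal D$ with*
$$Lh=\mathcal A(h,R'h)+\mathsf DX(h),\qquad\operatorname{tr}Lh=\mathcal B(h,R'h),$$
$$\mathcal A(h,w)=Ah+(gB_0+B_1)w+Z_1h+\mathsf r_1(h,w),$$
$$\mathcal B(h,w)=A'h+B_2w+Z_2h+\mathsf r_2(h,w).$$
*They have the following properties.*

1. *$A,A'\in\mathcal K^2$ are natural of weight 4, and $B_i\in\mathcal K^1$ are natural of weight 2. Moreover $\operatorname{div}B_1\in\mathcal K^1$.*
2. *$Z_i$ are differential operators of order at most two with $\mathcal O_N(1)$ coefficients, and $\mathsf r_i$ obey the bounds of Lemma 5.*
3. *At $(g,q)=(\eta,0)$,*
$$Ah=f_2\Box^2\bar h,\quad B_0=-(\tfrac13f_2+\tfrac16f_0)\Box,\quad B_2=-f_0\Box,\quad A'=B_1=0 .$$
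*Here $f_i=\alpha_i\ell+\beta_i$ with real constants, $\alpha_2\ne0$, and $\alpha_0\ne0$ if $\xi\ne\frac16$.*
4. *If $\xi=\frac16$, then $f_0=-b$, and one can take $A'\in\mathcal K^1$ and $B_2\in b\Box+\mathcal K^0$.*

*Proof.* **Step 1: lower-order terms.** Differentiate (1) and use Lemma 5. Varying the coefficients in front of $\Phi$ and $\Psi$, and the Einstein and cosmological terms, contributes to $Z_i$. The terms in $\dot\Phi^{\rm r},\dot\Psi^{\rm r}$ contribute to $\mathsf r_i$ and $X$, since $\nabla\nabla f=\mathsf D\nabla f+\frac12g\Box f$.

What remains is a natural cone operator $L^\natural$ of weight 4, where we read $m^2$ as $q-\xi R$.

**Step 2: the kernel off the diagonal.** Let $k_r$ denote any function of $\sigma$ occurring off the diagonal in $\mathcal K^r$. Thus $k_r$ is a combination of $\operatorname{Im}\sigma_+^{-r-2}$ and of $\operatorname{Im}(\sigma_+^j\log^l\sigma_+)$ with $j>-r-2$. Differentiation maps the $k_r$ onto the $k_{r+1}$, and $\sigma k_{r+1}$ is a $k_r$. We work modulo kernels of class $\mathcal K^2$ and suppress scalar coefficients.

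By (12), the kernel of $L^\natural$ is a sum of terms $\operatorname{Im}(\nabla^\beta H\,\nabla^{\beta'}H)$. At each of the two points there are either two derivatives or none. Terms with at most two derivatives in all lie in $\mathcal K^2$. In the others, each pair of derivatives either carries the free indices $ab$ or $c'd'$, or is traced and multiplied by $g$.

A derivative raises the order only when it falls on a function of $\sigma$, and then it produces a factor $\sigma_\bullet$. So, with the four free indices distributed in any way, only the following types occur:
$$\text{(i) }k_4\,\sigma_a\sigma_b\sigma_{c'}\sigma_{d'},\qquad\text{(ii) }k_3\,\sigma_\bullet\sigma_\bullet\sigma_\bullet V_\bullet,\qquad\text{(iii) }k_3\,\sigma_\bullet\sigma_\bullet\sigma_{\bullet\bullet},$$
$$\text{(iv) }k_3\,g_{ab}\sigma_{c'}\sigma_{d'}\ \text{ and }\ k_3\,\sigma_a\sigma_bg_{c'd'} .$$
Here $V$ is a smooth bitensor. For the traced terms we used
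$$\sigma^a\sigma_a=2\sigma,\qquad\sigma^b\sigma_{ab}=\sigma_a,\qquad\sigma^b\sigma_{bc'}=\sigma_{c'} .$$
These identities show that **the $ab$-trace of each type is a multiple of $k_3\sigma_{c'}\sigma_{d'}$**, and similarly for the $c'd'$-trace.

For any function $k(\sigma)$ and any bitensor $V_{bc'd'}$,
$$k'\sigma_{(a}V_{b)}=\mathsf D(kV)+\tfrac12g_{ab}\,k'\sigma^eV_e-k\,\mathsf DV .$$
Modulo the range of $\mathsf D$, this reduces type (i) to types (ii)–(iv). Applied again, it replaces each remaining term containing $\sigma_a$ or $\sigma_b$ by $\frac12g_{ab}$ times its trace. Only
$$k_3\,g_{ab}\sigma_{c'}\sigma_{d'}\qquad\text{and}\qquad k_3\,(\sigma_{ab}-g_{ab})\sigma_{c'}\sigma_{d'}$$
survive.

Choose $k_1$ with $k_1''=k_3$. Modulo $\mathcal K^2$, the kernel $a\,k_3\sigma_{c'}\sigma_{d'}$ is that of $(ak_1)\circ R'$. This defines $B_0$ and $B_1$. The same observation, applied to $\operatorname{tr}L^\natural$, defines $B_2$. Since $(\sigma_{ab}-g_{ab})\nabla^a\mathcal R^\alpha=0$, we have $\operatorname{div}B_1\in\mathcal K^1$.

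**Step 3: the diagonal.** All these choices are covariant. The two identities for $L^\natural$ therefore hold up to natural operators supported on the diagonal. By Lemma 4, these are Lorentz-invariant fourth-order operators plus operators of order at most two.

The invariant tensor-valued operators are spanned by $\Box^2h$, $g\Box^2\operatorname{tr}h$, $g\Box R'h$ and terms $\mathsf DX$. The scalar ones are spanned by $\Box^2\operatorname{tr}h$ and $\Box R'h$. All can be absorbed.

**Step 4: the flat values.** At $(\eta,0)$ the vacuum has $W=0$ and $\langle T\rangle=0$. So $L^\natural$ is the full linear response. It is Poincaré invariant, gauge invariant and conserved. Hence
$$L^\natural=\Box^2(f_2P_2+f_0P_0),$$
with $f_i$ polynomials in $\ell$. Here $\pi=\eta-\partial\partial/\Box$, $P_0h=\frac13\pi\,(\pi\cdot h)$ and $P_2h=\pi h\pi-P_0h$.

With $w=R'h$, modulo the range of $\mathsf D$,
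$$\Box^2P_0h=\tfrac13(\partial\partial-\eta\Box)w\equiv-\tfrac16\eta\Box w,\qquad\Box^2P_2h\equiv\Box^2\bar h-\tfrac13\eta\Box w .$$
Also $\operatorname{tr}L^\natural h=-f_0\Box w$.

By their weights, the flat $A,A',B_i$ are $\Box^2$ or $\Box$ times affine functions of $\ell$ with invariant coefficients. Such a decomposition is unique, for three reasons. At non-null momentum, the range of $\mathsf D$ contains no nonzero transverse traceless tensor. It contains no nonzero multiple of $\eta$. Finally, $\operatorname{tr}h$ and $R'h$ are independent. This gives the stated values and shows that the $f_i$ are affine.

At timelike momentum, the jump of $L^\natural$ across the cut of the logarithm is the Fourier transform of the commutator $\langle[T,T]\rangle$. By (13), in the rest frame it is a nonzero multiple of the form $\int_{S^2}|h^{ik}\Theta(\zeta)_{ik}|^2d\zeta$. Hence $\alpha_2\neq0$, and $\alpha_0$ is a nonzero multiple of $(6\xi-1)^2$. This agrees with [Ho, FW, GMMPS].

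**Step 5: $\xi=\frac16$.** Define $\mathcal B$ by differentiating (2) instead. By (12), the kernel of $\dot\Phi^\natural$ is in $\mathcal K^0$ on $\dot q$. On $h$ it is $k_2\sigma_{c'}\sigma_{d'}$ modulo $\mathcal K^1$. As in Steps 2 and 3, $\dot\Phi^\natural\in\mathcal K^0R'+\mathcal K^1$ up to a second-order differential operator. This proves property 4. ∎

Let $L^{\rm adv}$ be the linearization defined with the opposite time orientation, and let $L^t$ be the transpose of $L$.

**Lemma 7.** *$L^t-L^{\rm adv}$ is a differential operator of order at most two with smooth coefficients.*

*Proof.* Let $\mathcal V_k$ be the form $\mathcal V$ for the variation $(k,\xi R'k)$. Integration by parts shows that pairing a test tensor $k$ with the part of (1) linear in $W$ gives $-\mathcal V_k(W)$.

So each term of (12) contributes to $\langle k,Lh\rangle$ by applying $\mathcal V_k\otimes\mathcal V_h$ to a pair of kernels. Time reversal conjugates $H$ and $W$ and transposes $G_P$. Since $H$ and $W$ are Hermitian, these contributions equal the corresponding ones in $\langle L^{\rm adv}k,h\rangle$. For the first term of (12) this holds off the diagonal.

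Thus, up to the second-order terms of Step 1, $L^t-L^{\rm adv}$ is natural of weight 4 and supported on the diagonal. It vanishes at $(\eta,0)$ because $P_0,P_2$ are symmetric. Apply Lemma 4. ∎

## 5. Solving the linearized equation

**Proposition 8.** *There is a retarded linear map $F\mapsto h$ on symmetric tensors in $\mathcal D$ such that*
$$\|h\|_{H^k}\le C_k(\|F\|_{H^k}+N^k\|F\|_{L^2}),\qquad\|Lh-F\|_{L^2}\le CN\|\operatorname{div}(Lh-F)\|_{H^1}.$$
*The same holds if a second-order differential operator with $\mathcal O_N(1)$ coefficients is added to $L$.*

*Proof.* Such an addition only changes the $Z_i$. We treat $w$ as independent of $h$ and solve
$$\mathcal A(h,w)=F,\qquad\mathcal B(h,w)=\operatorname{tr}F .$$

Put $h=G^2\mathsf h$ and $w=G\mathsf w$. For our operators, the coefficients $a_0,a_1$ in Lemma 3(c) have weight zero, so they take their Minkowski values. By Proposition 6, Lemma 5 and (5), the system becomes
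$$f_2\bar{\mathsf h}-(\tfrac13f_2+\tfrac16f_0)(g\mathsf w)+(\ell S+S)(\mathsf h,\mathsf w)=F,$$
$$-f_0\mathsf w+(\ell S+S)(\mathsf h,\mathsf w)=\operatorname{tr}F .$$
If $\xi=\frac16$, property 4 removes $\ell S$ from the second row.

Apply $f_2^{-1}$ to the first row and $f_0^{-1}$ to the second. By Lemma 3(b), the result is a triangular operator with bounded inverse, plus a small operator.

Given $k$, choose $\mu$ large and replace $N$ by $\max(N,e^{2\mu})$. The Neumann series then converges in $\|\cdot\|_k$. Its terms do not depend on $k$, $\mu$ or $N$. So its sum is smooth and satisfies the first estimate.

It remains to recover the constraint $w=R'h$. Put
$$v=R'h-w,\qquad E=Lh-F,\qquad j=\operatorname{div}E,\qquad\tilde Bv=B_1v+\mathsf r_1(0,v).$$
With $X=X(h)$, Proposition 6 gives
$$E=gB_0v+\tilde Bv+\mathsf DX,\qquad\operatorname{tr}E=B_2v+\mathsf r_2(0,v).\tag{14}$$
We use the identities
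$$\operatorname{tr}\mathsf DX=-\operatorname{div}X,\qquad\operatorname{div}\mathsf DX=\tfrac12(\Box+\mathrm{Ric})X,$$
$$\operatorname{div}\operatorname{div}\mathsf DX=\tfrac12\Box\operatorname{div}X+\operatorname{div}(\mathrm{Ric}\,X).$$

One divergence of (14) gives
$$\tfrac12(\Box+\mathrm{Ric})X=j-\nabla B_0v-\operatorname{div}\tilde Bv.\tag{15}$$
Take a second divergence, apply $G$, and eliminate $\operatorname{div}X$ using the trace in (14). This gives
$$(3B_0-\tfrac12B_2)v=\tfrac12\big(\mathsf r_2(0,v)-\operatorname{tr}\tilde Bv\big)+G\operatorname{div}\big(j-\operatorname{div}\tilde Bv-\mathrm{Ric}\,X\big).\tag{16}$$
The Minkowski value of $3B_0-\frac12B_2$ is $-f_2\Box$.

Let $\mathsf n=\|f_2\Box v\|_1$. By Lemma 3(b), it controls $\|\Box v\|_1+\|\ell\Box v\|_1$. Lemma 3(c) in the form with $S\ell$, together with (11), gives
$$\|B_0v\|_1+\|\operatorname{div}\tilde Bv\|_1\le C\mathsf n,\qquad\|\tilde Bv\|_1+\|\mathsf r_2(0,v)\|_1\le C\mathsf n/\mu .$$

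By (5) and (15), $\|X\|_1\le C(\|j\|_1+\mathsf n)$. Then (16) gives $\mathsf n\le C\mu^{-1}(\|j\|_1+\mathsf n)$. For $\mu$ large we conclude that $\mathsf n+\|X\|_1\le C\|j\|_1$. The second estimate now follows from (14). ∎

## 6. Proof of Theorem A

### 6.1 Local existence

Work on $\Omega_T$ and put $N_{n+1}=N_n^{3/2}$. Start from the metric $g_0$ of the admissible datum. Given $g_n$, let $e_n$ be $\mathcal E(g_n)$ for $t\ge0$ and zero for $t\le0$. By admissibility, $e_n\in\mathcal D$.

Let $h_n$ be given by Proposition 8 at $g_n$ with $F=-e_n$, and set
$$g_{n+1}=g_n+\Pi_{N_{n+1}}h_n .$$
As long as $\sum_{i<n}\|h_i\|_{C^{k_0}}$ stays below a fixed small number, $g_n$ is $N_n$-regular with fixed constants.

Suppose $\|e_n\|_{L^2}\le C_0N_n^{-M}$. Lemma 2, (I), Proposition 8 and Sobolev embedding give
$$\|e_n\|_{H^k}\le C_kN_n^{k+1-M},\qquad\|h_n\|_{C^k}\le C_kN_n^{k+4-M}.\tag{17}$$
Write
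$$e_{n+1}=(e_n+Lh_n)+L(\Pi_{N_{n+1}}-1)h_n+(\text{quadratic remainder}).$$
We estimate the three terms in $L^2$.

- Differentiating $\operatorname{div}_g\mathcal E(g)=0$ shows that $\operatorname{div}Lh_n$ is bilinear in $h_n$ and $e_n$, with one derivative. By Proposition 8, the first term is at most $CN_n\|h_n\|_{C^2}\|e_n\|_{H^2}\le CN_n^{10-2M}$.
- By (4), the second is at most $C_kN_{n+1}^{-k}N_n^{k+k_0+4-M}$. For large $k$ this is at most $CN_n^{-2M}$.
- By (4), the third is at most $CN_n^{2k_0+8-2M}$.

For $M\ge4k_0+19$ it follows that
$$\|e_{n+1}\|_{L^2}\le C(M,C_0)\,N_{n+1}^{-M-1}.\tag{18}$$

Take $M=4k_0+19$ and $C_0=1$. Choose $N_0$ large, and then $T$ so small that $\|e_0\|_{L^2}\le N_0^{-M}$. By (17) and (18), the induction continues for all $n$.

Repeated use of (18) gives $\|e_n\|_{L^2}=O(N_n^{-M})$ for every $M$. By (17), $g_n$ converges in $C^\infty(\Omega_T)$. By (4), the limit solves $\mathcal E=0$ for $t\ge0$.

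The same construction works towards the past. Both halves have the Taylor series of $g_0$ on $\Sigma$, so they join to a smooth solution near $p$.

### 6.2 The datum determines the Taylor series

Let $g,g'$ be Gaussian metrics that both exhibit the admissibility of one datum. Suppose $g'-g=t^nk(\vec x)+O(t^{n+1})$ with $n\ge4$. We show that $k=0$.

Take a geometric-optics solution $u=e^{i\lambda\varphi}a$ for $g$, with compactly supported data, $\varphi|_{t=0}=\zeta\cdot\vec x$ and $\partial_t\varphi<0$. Assume that $|\zeta|=1$ at $p$ and that the leading amplitude is nonzero there.

Let $\phi[u]$ be the field smeared symplectically with the Cauchy data of $u$. By the microlocal spectrum condition, one of $\varpi(\phi[u]^*\phi[u])$ and $\varpi(\phi[u]\phi[u]^*)$ is $O(\lambda^{-\infty})$. Which one depends only on the sign of $\partial_t\varphi$. Their difference is the Klein–Gordon norm of $u$.

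For $g'$, the same Cauchy data split into two waves $u'+u''$, where $u''$ has the opposite frequency. By the triangle inequality for the seminorms defined by $\varpi$, both expectations for $u''$ are $O(\lambda^{-\infty})$. So its Klein–Gordon norm, and hence its amplitude, vanishes to all orders.

Near $p$ we therefore have $u'=e^\varrho u$, where $\varrho\sim\sum_{j\ge-1}\lambda^{-j}\varrho_j$ has zero Cauchy data. Substitute $t=s/\lambda$. Then $\varrho\sim\sum_{j\ge1}\lambda^{-j}r_j(s,\vec x)$, where each $r_j$ is a polynomial in $s$ divisible by $s^2$. The leading part of $P'-P$ is
$$t^nk^{ij}\partial_i\partial_j+\tfrac n2t^{n-1}(\operatorname{tr}k)\partial_t+\xi n(n-1)t^{n-2}\operatorname{tr}k .$$

Comparing powers of $\lambda$ in $P'u'\sim0$ gives $r_j=0$ for $j<n$. At $p$ it gives
$$r_n''-2ir_n'=s^nk(\zeta,\zeta)+\tfrac{in}2s^{n-1}\operatorname{tr}k-\xi n(n-1)s^{n-2}\operatorname{tr}k .$$
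Multiply by $e^{-2is}$ and integrate from $0$ to $-i\infty$. The left side gives zero. Hence
$$k(\zeta,\zeta)+(4\xi-1)\operatorname{tr}k=0\quad\text{for all unit }\zeta .$$
So $k$ is pure trace, and $k=0$ if $\xi\neq\frac16$.

If $\xi=\frac16$, use (2). By the wave equation, the equal-time two-point functions for $g$ and $g'$ have the same $t$-derivatives at $t=0$ through order $n-3$. At spatial distance $r$, the $j$-th such derivative of $H'-H$ is $O(r^{n-2-j}|\log r|)$, by the geodesic and transport equations. This tends to zero for $j\le n-3$. Thus $\Phi'-\Phi=O(t^{n-2})$.

The curvatures also differ by $O(t^{n-2})$. The coefficient of $t^{n-4}$ in the difference of the two equations (2) now gives $b\operatorname{tr}k=0$. So again $k=0$.

### 6.3 Local uniqueness

Let $g,g'$ be solutions near $p$ with the same datum, in Gaussian coordinates. By §6.2, $h=(g'-g)1_{t\ge0}$ belongs to $\mathcal D$. It has $h_{0a}=0$. Take $g$ as the background and put $\varepsilon=\|h\|_{C^{k_0}(\Omega_T)}$. Then $\varepsilon\le CT$, and $\|Lh\|_{C^0}\le C\varepsilon^2$ by (4).

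Let $\psi^{ik}$ be a smooth symmetric spatial tensor on $t\ge0$, supported in $\Omega_{T'}$ for some $T'<T$. Complete it to a conserved tensor $F$ with $F^{ik}=\psi^{ik}$. In Gaussian coordinates, $\nabla_aF^{ab}=0$ consists of ordinary differential equations in $t$, first for $F^{0i}$ and then for $F^{00}$. Solving them backwards gives $F$ supported in $\Omega_{T'}$, with $\|F\|_{L^2}\le C\|\psi\|_{H^2}$.

Since $\mathcal E(g)=0$, covariance gives $L(\mathrm{Lie}_Vg)=0$ for compactly supported vector fields $V$. Hence $\operatorname{div}L^t=0$.

By Lemma 7, the time-reversed Proposition 8 applies to $L^t$ on $\{t\ge\max(0,|\vec x|/2-T)\}$. It yields $y$ with $L^ty=F$ exactly and $\|y\|_{L^2}\le C\|F\|_{L^2}$. By causality, $y$ is supported in $\Omega_{T'}$. Therefore
$$|\langle h,\psi\rangle|=|\langle h,F\rangle|=|\langle Lh,y\rangle|\le C\varepsilon^2\|\psi\|_{H^2}.$$

Take for $\psi$ the derivatives of the kernel of $\Pi_\theta$. This gives $\|\Pi_\theta h\|_{C^{k_0}}\le C\theta^{k_0+4}\varepsilon^2$. Since $h$ is smooth,
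$$\varepsilon\le C\theta^{k_0+4}\varepsilon^2+C\theta^{-3(k_0+4)}.$$
If $\varepsilon>0$, choose $\theta^{k_0+4}=\varepsilon^{-1/2}$ to get $\varepsilon\le C\varepsilon^{3/2}$. This is impossible for small $T$. So $g=g'$ near $p$ for $t\ge0$, and likewise for $t\le0$. This proves (b).

### 6.4 Gluing and stability

Put the local solutions of §6.1 in Gaussian coordinates. This does not change their Taylor series on $\Sigma$. By §6.3, their germs agree at common points of $\Sigma$. By paracompactness, they come from one metric on a neighbourhood of $\Sigma$.

Shrink this neighbourhood so that $\Sigma$ is a Cauchy surface. The state with Cauchy data $\varpi$ is positive because $\varpi$ is. It is Hadamard by the first paragraph of §2. By causality, $\mathcal E=0$ near each point of $\Sigma$. Shrinking once more proves (a).

For convergent data, the localized backgrounds of §2 converge, so all constants above are uniform. The solutions therefore exist on a common neighbourhood of $p$ and are bounded there in $C^\infty$. By (3), each subsequential limit solves the limiting problem. By §6.3, all these limits agree on a fixed neighbourhood of $p$. This proves (c). ∎

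## 7. Proof of Theorem B

Let $\xi\ne\frac16$. Then the tensors $\Theta(\zeta)$ of (13) span the symmetric spatial tensors. Define $\mathcal C_\xi$ as the interior of the convex cone generated by
$$\tfrac12(dt^2+\zeta^2)\pm\Theta(\zeta),\qquad(dt+\zeta)^2,\qquad|\zeta|=1 .$$
These generators span all symmetric tensors. Their average is a positive multiple of $dt^2+\frac13\gamma$, which therefore lies in $\mathcal C_\xi$.

Let $\Sigma$ be closed. For a smooth real symmetric bisolution $B$ on the background $g_0$, let $T[B]$ be the part of (1) linear in $W$, evaluated on $B$. Put
$$\mathcal T_nB=(T_{0a},\,T_{ik},\,\partial_tT_{ik},\dots,\partial_t^nT_{ik})\big|_\Sigma .$$
By the wave equation, this is a differential expression of order at most $n+2$ in the Cauchy data of $B$, restricted to the diagonal. We extend it to nonsymmetric kernels by symmetrizing. Its *top component* is $\partial_t^nT_{ik}$ if $n\ge1$, and all of $T_{ab}$ if $n=0$.

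For a finite tuple $\psi$ of real Cauchy data, put $\mathcal T_n(\psi)=\mathcal T_n\sum\psi_i\otimes\psi_i$. Concatenating tuples adds these values.

**Proposition 9.** *Let $s$ be a smooth symmetric tensor with values in $\mathcal C_\xi$ along $\Sigma$, and let $s_n$ be its components corresponding to $\mathcal T_n$. There is a smooth positive semidefinite bisolution $B$ with $\mathcal T_nB=s_n$ for all $n$.*

*Proof.* We adapt Nash's combination of oscillations and free maps [Na].

In a chart, take a constant covector $\zeta\neq0$, a vector $e\in\mathbb C^2$, and the Cauchy data
$$u_\lambda=e^{i\lambda\zeta\cdot\vec x}(e_1,\lambda|\zeta|e_2).$$
For real compactly supported $a,a'$, let $B_\lambda=\operatorname{Re}(au_\lambda\otimes a'\bar u_\lambda)$.

The exponentials cancel on the diagonal. So $\mathcal T_nB_\lambda$ is a polynomial in $\lambda$ of degree at most $n+2$, and only its top component can reach that degree. The leading coefficient is $aa'|\zeta|^{n+2}$ times the flat plane-wave value.

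For $e=(\cos\vartheta,-\sin\vartheta)$, that value comes from the $n$-th time derivative of (13). For $n\ge1$ we thus obtain both signs of $\Theta(\zeta/|\zeta|)$. For $n=0$, these choices and $e=(1,i)$ give the generators of $\mathcal C_\xi$.

**Step 1: approximation.** Locally, a section of $\mathcal C_\xi$ is a combination of finitely many generators with smooth positive coefficients. Likewise, any symmetric spatial tensor is such a combination of finitely many $\pm\Theta$.

Use a partition of unity by squares, and the tuples formed from the real and imaginary parts of $\lambda^{-1-n/2}au_\lambda$. Letting $\lambda\to\infty$ gives two facts.

- Every section of $\mathcal C_\xi$ is a $C^\infty$ limit of values $\mathcal T_0(\psi)$.
- For $n\ge1$, every $(0,\dots,0,s')$ is a $C^\infty$ limit of values $\mathcal T_n(\psi)$ whose kernels tend to zero in $C^{n-1}$.

**Step 2: openness.** Call a tuple *$n$-free* if its $(n+2)$-jets span the jet space of Cauchy data at every point. Such tuples exist and can be scaled to be arbitrarily small. We claim that $\mathcal T_n$ is an open map, in the $C^\infty$ topology, on $n$-free tuples of a given length.

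Take $a'=1$ near $\operatorname{supp}a$. For the kernel $\partial_\lambda^{j+2}B_\lambda|_{\lambda=0}$, all components of $\mathcal T_j$ vanish except the top one. That component is $a$ times a member of a spanning family, and $a$ is arbitrary.

Solve successively for $j=0,\dots,n$. For any target $s'$ we obtain a kernel
$$B'(x,y)=\sum_l(D_ls')(x)\,B_l(x,y)\qquad\text{with}\qquad\mathcal T_nB'=s' .$$
Here the $D_l$ are linear differential operators and the $B_l$ are fixed smooth kernels.

If $\psi$ is $n$-free, pointwise least squares gives $\dot\psi$ such that $2\sum\dot\psi_i(x)\otimes\psi_i(y)$ and $B'(x,y)$ have the same $(n+2)$-jet in $y$ at $y=x$. Then $D\mathcal T_n(\psi)\dot\psi=s'$.

This right inverse is a differential operator depending smoothly on the jets of $\psi$, so it is smooth tame. A smooth tame map whose derivative has a smooth tame family of right inverses is locally surjective [Ha, III.1.1.3]. This proves the claim.

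**Step 3: induction.** We construct tuples with $\mathcal T_n=s_n$ that contain an $n$-free subtuple.

For $n=0$, take a $0$-free $\psi$ so small that $s_0-\mathcal T_0(\psi)$ still lies in $\mathcal C_\xi$. Approximate this difference by Step 1. Remove the error by perturbing $\psi$, using Step 2.

To pass from $n$ to $n+1$, append a very small $(n+1)$-free tuple $\psi$. Restore $\mathcal T_n=s_n$ by slightly perturbing the old free subtuple. The error in $\mathcal T_{n+1}$ is now of the form $(0,\dots,0,s')$. Make it arbitrarily small by appending a tuple from Step 1, and remove it by perturbing $\psi$.

This step can be made to change the kernel by at most $2^{-n}$ in $C^n$. The kernels therefore converge in $C^\infty$. Their limit is positive semidefinite and has $\mathcal T_n=s_n$ for all $n$. ∎

Suppose now that a Hadamard state on $g_0$ has $-\mathcal E\in\mathcal C_\xi$ along $\Sigma$. Apply Proposition 9 with $s=-\mathcal E$. Then $\omega+B$ is the two-point function of a quasifree Hadamard state. For this state, $\mathcal E_{0a}=0$ on $\Sigma$ and $\mathcal E_{ik}$ vanishes to infinite order. Since $\operatorname{div}\mathcal E=0$, all of $\mathcal E$ vanishes to infinite order. The datum is admissible, and Theorem A gives a solution with the Taylor series of $g_0$.

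**Proof of (b).** Fix any Hadamard state. For small $\kappa$, the tensor $-\kappa\mathcal E=\mathrm{Ein}+\Lambda g_0-\kappa\langle T\rangle$ lies in $\mathcal C_\xi$, so the preceding argument applies. For the last assertion, take $g_0=-dt^2+(1+2ct)\gamma_0$ with $c$ large. On $\Sigma$ it has $\mathrm{Ein}+\Lambda g_0=3c^2(dt^2+\frac13\gamma_0)+O(1)$.

**Proof of (a).** We may assume $\Sigma=\mathbb T^3$. It suffices to find a Hadamard state with $-\mathcal E(p)\in\mathcal C_\xi$, since we can then apply Proposition 9 to a tensor $s$ that equals $-\mathcal E$ near $p$.

In fact $\langle T\rangle(p)$ takes every value. The values form a convex set, so it is enough to show that no nonzero linear functional $z^{ab}\langle T_{ab}\rangle(p)$ is bounded below. We use the negative-energy mechanism of [EGJ] and scaling.

Consider the massless field in Minkowski space. By (13), the matrix elements of $T_{ab}(0)$ between the vacuum and pairs of particles span all symmetric tensors as the rest frame varies. Hence, for some complex test function $f$ and small $\epsilon\in\mathbb C$, the vector $(1+\epsilon\,{:}\phi(f)^2{:})|0\rangle$ has $z^{ab}\langle T_{ab}(0)\rangle<0$.

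In normal coordinates at $p$, put $f_\lambda=\lambda^3f(\lambda\,\cdot)$. Apply the same polynomial in $\phi(f_\lambda)$ to a quasifree Hadamard state, and normalize. By Wick's theorem, the two-point function changes by a smooth finite-rank kernel, built from pairings of $\omega$ with $f_\lambda$ and $\bar f_\lambda$.

By the form of $H_J$, this kernel converges in $C^2$ after rescaling to its Minkowski counterpart. So $z^{ab}\langle T_{ab}\rangle(p)$ tends to $-\infty$ like $-\lambda^4$. ∎

## References

- [BGP] C. Bär, N. Ginoux, F. Pfäffle, *Wave Equations on Lorentzian Manifolds and Quantization*, EMS, 2007.
- [EGJ] H. Epstein, V. Glaser, A. Jaffe, Nuovo Cimento 36 (1965) 1016.
- [FNW] S. Fulling, F. Narcowich, R. Wald, Ann. Phys. 136 (1981) 243.
- [FSW] S. Fulling, M. Sweeny, R. Wald, Commun. Math. Phys. 63 (1978) 257.
- [FW] É. Flanagan, R. Wald, Phys. Rev. D 54 (1996) 6233.
- [GMMPS] S. Galanda, P. Meda, S. Murro, N. Pinamonti, G. Schmid, arXiv:2604.01047.
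- [GS] H. Gottschalk, D. Siemssen, Ann. Henri Poincaré 22 (2021) 3915; arXiv:1809.03812.
- [Ha] R. Hamilton, Bull. Amer. Math. Soc. 7 (1982) 65.
- [Ho] G. Horowitz, Phys. Rev. D 21 (1980) 1445.
- [Hö] L. Hörmander, Ark. Mat. 11 (1973) 1.
- [HW] S. Hollands, R. Wald, Commun. Math. Phys. 223 (2001) 289.
- [JA1] B. Juárez-Aubry, Ann. Henri Poincaré 23 (2022) 1451.
- [JA2] B. Juárez-Aubry, Phys. Lett. B (2026) 140349; arXiv:2412.08402.
- [JKMS] B. Juárez-Aubry, B. Kay, T. Miramontes, D. Sudarsky, JCAP 01 (2023) 040; arXiv:2205.11671.
- [JM] B. Juárez-Aubry, S. Modak, J. Math. Phys. 63 (2022) 092303.
- [Mo1] V. Moretti, Commun. Math. Phys. 212 (2000) 165.
- [Mo2] V. Moretti, Commun. Math. Phys. 232 (2003) 189.
- [MPS] P. Meda, N. Pinamonti, D. Siemssen, Ann. Henri Poincaré 22 (2021) 3965.
- [Na] J. Nash, Ann. of Math. 63 (1956) 20.
- [No] D. Noakes, J. Math. Phys. 24 (1983) 1846.
- [Pi] N. Pinamonti, Commun. Math. Phys. 305 (2011) 563.
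- [PS] N. Pinamonti, D. Siemssen, Commun. Math. Phys. 334 (2015) 171.
- [Ra] M. Radzikowski, Commun. Math. Phys. 179 (1996) 529.
- [Sa] K. Sanders, Ann. Henri Poincaré 23 (2022) 1321.
- [St] E. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton, 1970.
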